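# Pólya's theorem and Benoist–Quint rigidity on homogeneous spaces of infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be any discrete subgroup of a simple Lie group $G$, and let $\mu$ be a Zariski-dense probability measure on $G$ with an exponential moment. We show that the $\mu$-walk on $G/\Lambda$ is recurrent or transient according to the type of Brownian motion. This holds from every starting point if $\mu$ generates a dense subgroup, and outside a set of Hausdorff dimension zero in general. If $G/\Lambda$ has bounded geometry and at most quadratic volume growth, we prove that non-atomic stationary Radon measures are Haar and that orbits of Zariski-dense subgroups are discrete or dense. We make no arithmetic or absolute continuity assumption.

## 1. Introduction

Throughout, $G$ is a connected non-compact simple real matrix group, $\Lambda<G$ is an arbitrary discrete subgroup, and $X=G/\Lambda$. A right-invariant Riemannian metric on $G$ gives $X$ a distance $d$ and a $G$-invariant volume $m$. We call $X$ *recurrent* or *transient* according to its Brownian motion.

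The probability measure $\mu$ on $G$ has a finite exponential moment, and its support generates a Zariski-dense subgroup $\Gamma_\mu$. Such a subgroup is either dense or discrete. The walk from $x$ is $x_n=g_n\cdots g_1x$, where the $g_i$ are independent with law $\mu$.

### Previous results

Hennion and Roynette [HR] proved a recurrence–transience dichotomy, valid at every point, for spread-out measures; see also [Pr]. Bruère [Br1] removed the spread-out assumption for quotients by *algebraic* subgroups and gave a criterion of Pólya type. In [Br2] she considered whether the dichotomy holds whenever $\mu$ generates a dense subgroup, and showed that it fails on a homogeneous space of a free group.

For lattices the theory is well developed [EM, BQ1, BH], and [EL] treats stationary *probability* measures for general $\Lambda$. In infinite volume, the known recurrence criteria for singular $\mu$ concern *Haar-almost every* starting point. Conze–Guivarc'h [CG] and Bénard [Be2] treat abelian covers, and Bénard [Be1] treats all $\Lambda$ in rank one. Bénard [Be3] classified stationary Radon measures for certain walks on $\mathbb T^d\times\mathbb R$. There the displacement along $\mathbb R$ does not depend on the current point.

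### New results

Let $\Omega$ be the set of $x\in X$ for which the following statement **fails**: almost surely, $(x_n)$ is dense in $X$ if $X$ is recurrent, and tends to infinity if $X$ is transient.

**Theorem A.** *Let $\Lambda$ be any discrete subgroup.*

1. *If $\Gamma_\mu$ is dense, then $\Omega=\emptyset$. If moreover $X$ is recurrent, every $\mu$-stationary Radon measure is a multiple of $m$.*
2. *In general, $\Omega$ has Hausdorff dimension zero. If $X$ is recurrent, every $\mu$-stationary Radon measure vanishing on sets of dimension zero is a multiple of $m$.*

**Theorem B.** *Suppose that the injectivity radius of $X$ is bounded below, and that $m(B(o,R))\le CR^2$ for some $o\in X$ and all $R\ge1$.*

1. *Outside a countable set of starting points, the walk is almost surely dense.*
2. *Every non-atomic $\mu$-stationary Radon measure is a multiple of $m$.*
3. *If $\Gamma\subset G$ is a Zariski-dense subsemigroup, every closed set $Y\subsetneq X$ with $\Gamma Y\subset Y$ is discrete. Thus every $\Gamma$-orbit is either closed and discrete, or dense.*

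Theorem B extends the Benoist–Quint theorem to $\mathbb Z$- and $\mathbb Z^2$-covers of compact quotients. It also applies to spaces that cover no space of finite volume. If $G$ has property (T), then $X$ is recurrent only when $\Lambda$ is a lattice. So the infinite-volume cases of Theorem B come from real and complex hyperbolic geometry.

Exceptional points do occur when $\Gamma_\mu$ is discrete. If $\Gamma_\mu\subset\Lambda$, the base point is fixed. If $X$ is a $\mathbb Z$-cover of a compact $G/\Lambda_0$, and $\mu$ is carried by $\Lambda_0$ with non-zero mean in $\mathbb Z$, the base point is transient. We do not determine $\Omega$ exactly in the discrete case, and we do not classify orbit closures in transient spaces.

### Method

We follow the scheme "positive dimension, high dimension, spectral estimate" of [BFLM, BH]. In our setting there is no finite invariant measure, no spectral gap and no arithmetic structure.

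Section 3 shows that hitting probabilities have fractional $L^2$ regularity. Sections 4 and 5 prove a contraction inequality for an $L^{1+p}$ energy, valid for every $\Lambda$, which makes the law of the walk almost full-dimensional. Section 6 combines the two: the law may be smoothed at every step with summable total error. Sections 7 and 8 supply the initial dimension and conclude.

Step 2 of Section 4 is a soft form of the subcritical multislicing estimates of [BH], proved here by a Harder–Narasimhan type argument. Lemma 1 adapts [EM, GLM]. Lemma 2 is in the spirit of [DD].

## 2. Preliminaries

Replacing $\mu$ by $(\delta_e+\mu)/2$ changes none of the statements, so we assume $\mu\{e\}\ge1/2$. We take $G$ stable under transposition and use the Hilbert–Schmidt norm on matrices and on $\mathfrak g$. Put
$$D=\dim G,\quad |g|=\|g\|_{op}\|g^{-1}\|_{op},\quad \gamma_n=g_n\cdots g_1,\quad Pw(x)=\int w(gx)\,d\mu(g).$$
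The element $g$ acts on $X$ with bi-Lipschitz constant $|g|$, and $d(x,gx)\le C(1+\log|g|)$.

Fix a small ball $\mathbf B\subset\mathfrak g$ centred at $0$. Put $O_t=\exp(e^{-t}\mathbf B)$, and let $S_tw(x)$ be the average of $w(hx)$ over $h\in O_t$. Constants $c,C>0$ may depend on $X$ and $\mu$.

The Lyapunov vector of the law of $g_1^{-1}$ is regular [BQ2, Theorem 10.9]. Let $\lambda_1>\dots>\lambda_r$ be its eigenvalues on $\mathfrak g$, with multiplicities $d_j$. They are symmetric about $0$. Summing the first $j$ eigenspaces and translating, we attach to each point $F$ of the flag manifold $\mathcal F$ a filtration
$$U_1(F)\subset\dots\subset U_r(F)=\mathfrak g.$$
The space $E(F)=U_1(F)$ is a translate of the highest root space $\mathfrak g_\theta$; put $k=\dim\mathfrak g_\theta$. We have $U_{r-1}(F)=E(F)^\perp$ for the Killing form. One of the $U_j(F)$ is the minimal parabolic subalgebra $\mathfrak p(F)$.

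We use two standard facts.

**(F1)** (Oseledets; see [Ka].) Almost surely there is a flag $F$ such that $\mathrm{Ad}(\gamma_n)^{-1}\mathbf B$ and $\sum_j(U_j(F)\cap e^{n\lambda_j}\mathbf B)$ contain each other up to dilation by $e^{o(n)}$. The law of $F$ is the stationary measure for the law of $g_1^{-1}$.

**(F2)** Let $F_1,\dots,F_N$ be independent, each stationary for the law of $g_1$ or of $g_1^{-1}$. Let $\Phi\ne0$ be a function on $\mathcal F^N$ that is polynomial in the orthogonal projections onto the $U_j(F_l)$. Then
$$\mathbb P(|\Phi|\le\rho\sup|\Phi|)\le C\rho^c,$$
with $c,C$ uniform for bounded $N$ and bounded degree.

For $N=1$, let $v(F)$ be the tensor product of unit Plücker vectors of the $U_j(F)$. Then $\Phi$ is a linear form in an even tensor power of $v(F)$. These powers span an irreducible proximal representation, so (F2) is Guivarc'h's regularity theorem [BQ2, Theorem 14.1]. The general case follows by induction on $N$.

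Put $\bar d=\min(d,1)$. For a small fixed $r_0$, put
$$\operatorname{sys}(x)=\min\big(r_0,\ \inf\{\|Y\|:Y\ne0,\ \exp(Y)x=x\}\big).$$
By the Zassenhaus lemma [Ra, Chapter VIII], the $Y$ with $\|Y\|<r_0$ and $\exp(Y)x=x$ generate a nilpotent subalgebra $\mathfrak n_x$. Volume counting gives
$$\#\{h\in O_0^2:hx=y\}\le C\operatorname{sys}(x)^{-D}.\tag{1}$$

**Lemma 1.** *There is $\sigma\in(0,1)$ such that, for all $n$ and $x\ne y$,*
$$\mathbb E\operatorname{sys}(\gamma_nx)^{-\sigma}\le C\operatorname{sys}(x)^{-\sigma},\qquad \mathbb E\,\bar d(\gamma_nx,\gamma_ny)^{-\sigma}\le Ce^{-cn}\bar d(x,y)^{-\sigma}+C\operatorname{sys}(x)^{-\sigma}.$$

*Proof.* We first show that a nilpotent subalgebra $\mathfrak n$ satisfies $\mathfrak n\cap\mathfrak p(F)=0$ almost surely. Its algebraic hull is $\mathfrak t\oplus\mathfrak u$, where $\mathfrak t$ consists of its semisimple elements and $\mathfrak u$ of its nilpotent elements. Since $\mathfrak p(F)$ is stable under Jordan decomposition, we may treat the two separately.

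The algebra $\mathfrak u$ lies in the nilradical of a minimal parabolic, which meets every opposite parabolic trivially. For generic $F$, the vector $v(F)$ has a non-zero component in every complex $\mathfrak t$-weight space of the span of $v(\mathcal F)$. An element of $\mathfrak t\cap\mathfrak p(F)$ then acts on that span as a scalar, and so vanishes.

Let $m_{\mathfrak n}(g)$ be the least expansion of $\mathrm{Ad}(g)$ on $\mathfrak n\ne0$. If $\mathfrak n_n\to\mathfrak n$, then (F1) gives $\liminf n^{-1}\log m_{\mathfrak n_n}(\gamma_n)\ge c$ almost surely. Nilpotent subalgebras form a compact set, and $n^{-1}\log|\gamma_n|$ is uniformly integrable. So some $n_0$ satisfies $\mathbb E\log m_{\mathfrak n}(\gamma_{n_0})\ge1$ for all $\mathfrak n$. For small $\sigma$ it follows that $\sup_{\mathfrak n}\mathbb E\,m_{\mathfrak n}(\gamma_{n_0})^{-\sigma}<1$. The first assertion follows by iterating
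$$\operatorname{sys}(gx)\ge\min\big(r_0/|g|,\ m_{\mathfrak n_x}(g)\operatorname{sys}(x)\big),$$
where the second entry is omitted if $\mathfrak n_x=0$.

Taking $\mathfrak n=\mathbb RY$ gives $\mathbb E\|\mathrm{Ad}(\gamma_n)Y\|^{-\sigma}\le Ce^{-cn}\|Y\|^{-\sigma}$. If $|g|^2d(x,y)\le c\operatorname{sys}(x)$ and $y=\exp(Y)x$ with $Y$ shortest, then $d(gx,gy)\asymp\|\mathrm{Ad}(g)Y\|$. Otherwise $\bar d(gx,gy)\ge c|g|^{-3}\operatorname{sys}(x)$. So for one large $n$,
$$\mathbb E\,\bar d(\gamma_nx,\gamma_ny)^{-\sigma}\le\tfrac12\bar d(x,y)^{-\sigma}+C\operatorname{sys}(x)^{-\sigma}.$$
Iterate this, using the first assertion. ∎

## 3. Regularity of hitting probabilities

For real $w\in L^2(X)$, put $w^g(x)=w(gx)$ and
$$\ell_w(g)=\|w^g-w\|_2,\qquad \omega(w)=\sup_{O_0}\ell_w,\qquad \mathcal D(w)=\langle w-Pw,w\rangle=\tfrac12\int\ell_w^2\,d\mu.$$
The function $\ell_w$ is symmetric and subadditive, so $\ell_w(g)\le C(1+\log|g|)\,\omega(w)$. Also $\ell_{w^g}(h)=\ell_w(ghg^{-1})$. Comparing $O_t$ with $O_th$ gives
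$$\|w-S_tw\|_2\le\sup_{O_t}\ell_w,\qquad \ell_{S_tw}(h)\le Ce^t\|h-1\|\sup_{O_t}\ell_w\quad(h\in O_t).\tag{2}$$
For a function or distribution $b$ on $G$, write $\pi(b)w=\int b(g)w^g\,dg$.

**Lemma 2.** *For every $\eta>0$ there are $n\geq1$ and $b\in C_c^\infty(G)$ with $\|P^n-\pi(b)\|_{L^2\to L^2}\le\eta$.*

*Proof.* For a smooth function $a$ on the sphere of $\mathfrak g^*$, choose an invariant classical pseudodifferential operator of order $0$ on $G$, with principal symbol $a$ and compactly supported convolution kernel. It defines a bounded operator $\mathrm{Op}(a)$ on $L^2(X)$: apply the local $L^2$ bound on $G$ to $h\mapsto w(hx)$ and integrate over $x$.

Let $\mathfrak B$ be the $C^*$-algebra generated by these operators and by the convolutions with finite measures. The closure $\mathfrak J$ of $\pi(C_c^\infty(G))$ is an ideal of $\mathfrak B$. Invariant operators of order $-1$ with compactly supported kernel have kernel in $L^1(G)$, so they lie in $\mathfrak J$. By the symbol calculus, $\mathrm{Op}$ therefore induces a $G$-equivariant unital $*$-homomorphism from the continuous functions on the sphere to $\mathfrak B/\mathfrak J$.

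By Furstenberg's lemma, $\Gamma_\mu$ preserves no probability measure on the sphere. By compactness, the same holds for finitely many elements $h_2,\dots,h_l$ of the support, and for all nearby tuples. Put $h_1=e$.

The average of the unitaries $w\mapsto w^{h_i}$ has norm less than $1$ in $\mathfrak B/\mathfrak J$. Otherwise some state would equal $1$ on each of them. That state would be invariant under conjugation by them, and would give an invariant probability measure on the sphere.

Now $P$ is the expectation of such an average over $l$ independent samples of $\mu$, and tuples as above occur with positive probability. The quotient norm of an operator $R$ equals $\lim_{j\to\infty}\|(1-S_j^2)R\|$. Dominated convergence shows that $P$ has quotient norm less than $1$. Take a power. ∎

**Lemma 3.** *There are $\tau\in(0,1)$ and $n_*\geq1$ such that, with $[w]=\sup_{h\ne e}\ell_w(h)/\|h-1\|^\tau$:*

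(a) $[Pw]\le C[w]$ *and* $[P^{n_*}w]\le\frac12[w]+C\omega(w)$;

(b) $\omega(w)^2\le C\mathcal D(w)$;

(c) $|\langle w-Pw,v\rangle|\le C\omega(w)\omega(v)$.

*Proof.* (a) The first bound follows from $[w^g]\le|g|^\tau[w]$.

For the second, take $\eta$ small and $n,b$ from Lemma 2. Choose $K$ so large that $K^{-1/2}\le\eta$ and $\mathbb P(|\gamma_n|>\sqrt K)\le\eta^2$. Then choose $\tau$ so small that $K^\tau\le2$ and $\mathbb E|\gamma_n|^{2\tau}\le2$. Let $\rho=\|h-1\|$ be small and put $e^{-t}=K\rho$. By (2),
$$\ell_{P^n(w-S_tw)}(h)\le C(\eta+C_b\rho)(K\rho)^\tau[w],$$
$$\ell_{P^nS_tw}(h)\le CK^{-1/2}(K\rho)^\tau[w]+C\rho^\tau[w]\,\mathbb E\big[|\gamma_n|^\tau;\,|\gamma_n|>\sqrt K\big].$$
For $\rho$ below some threshold, the sum is at most $C\eta\rho^\tau[w]$, with $C$ independent of $\eta$. Above the threshold, $\ell_{P^nw}(h)\le C'(1+\log|h|)\omega(w)\le C''\rho^\tau\omega(w)$.

(b) Given any $\eta>0$, take $n$ from Lemma 2 and split $w=(w-S_0w)+S_0w$. We have $[S_0w]\le C\omega(w)$ and $\|w-P^nw\|_2\le n\sqrt{2\mathcal D(w)}$. Hence, on some neighbourhood $V_\eta$ of $e$,
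$$\ell_w\le3\eta\,\omega(w)+C_\eta\mathcal D(w)^{1/2}.$$

Take $D$ independent copies $\gamma_n^{(i)}$ of the random product, with flags $F_i$ as in (F1). By (F2), with probability at least $0.9$ there are unit vectors $Y_i\in E(F_i)$ with $|\det(Y_i)|\ge c$. The products $\prod_i\exp(t_iY_i)$ with $|t_i|\le1$ then cover a fixed neighbourhood of $e$.

For $n$ large in terms of $\eta$, with probability at least $0.9$ each $\gamma_n^{(i)}$ conjugates $\exp([-1,1]Y_i)$ into $V_\eta$. With probability at least $1/2$, we have $\sum_i\ell_w(\gamma_n^{(i)})\le C_\eta\mathcal D(w)^{1/2}$. Choose an outcome with all three properties. Subadditivity gives
$$\omega(w)\le C\eta\,\omega(w)+C_\eta\mathcal D(w)^{1/2},$$
with $C$ independent of $\eta$. Take $\eta$ small.

(c) The function $q(g)=\langle w^g-w,v\rangle$ satisfies $|q(gh)-q(g)-q(h)|\le\ell_w(g)\ell_v(h)$. Since $\mathfrak g=[\mathfrak g,\mathfrak g]$, each element of $O_0$ is a product of boundedly many commutators of elements of a fixed compact set. So $|q|\le C\omega(w)\omega(v)$ on $O_0$. It follows that $|q(g)|\le C(1+\log|g|)^2\omega(w)\omega(v)$ on $G$. Integrate against $\mu$. ∎

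From now on, $0\le\varphi\le f$ are smooth compactly supported functions with $f\neq0$, and $\varepsilon$ is the reciprocal of a large integer. Define
$$W_N(x)=\mathbb E_x\sum_{n<N}\varepsilon\varphi(x_n)\prod_{j<n}(1-\varepsilon f(x_j)),\qquad W^\varepsilon=\lim_{N\to\infty}W_N\le1.$$
When $\varphi=f$, the sum telescopes, and
$$W^\varepsilon(x)=1-\mathbb E_x\prod_{n}(1-\varepsilon f(x_n))\ \searrow\ \mathbb P_x\Big(\sum_n f(x_n)=\infty\Big)\quad\text{as }\varepsilon\to0.\tag{3}$$
In general $W_{N+1}=\varepsilon\varphi+(1-\varepsilon f)PW_N$. Therefore
$$W_N-PW_N=\varepsilon(\varphi-fPW_N)-(W_{N+1}-W_N),\qquad \mathcal D(W_N)\le\varepsilon\, m(\varphi W_N).\tag{4}$$
Let $0\le\chi\le1$ be Lipschitz, compactly supported, and equal to $1$ on the support of $f$. Pairing (4) with $\chi$ and using Lemma 3 gives
$$\varepsilon\,|m(\varphi)-m(fPW_N)|\le C\sqrt{\varepsilon\, m(\varphi W_N)}\;\omega(\chi)+m\big((W_{N+1}-W_N)\chi\big).\tag{5}$$

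**Lemma 4.** *For fixed $\varphi,f$, the seminorms $[P^jW_N]$ are bounded uniformly in $j$, $N$ and small $\varepsilon$.*

*Proof.* By (4), $\mathcal D(P^jW_N)\le\varepsilon m(\varphi)$, so $\omega(P^jW_N)$ is bounded. Also
$$[\varphi-fPW_N]\le[\varphi]+[f]+C\|f\|_\infty[W_N].$$
Iterating the recursion $n_*$ times and using Lemma 3(a) gives
$$[W_{N+n_*}]\le\big(\tfrac12+C\varepsilon\|f\|_\infty\big)\max_{n<N+n_*}[W_n]+C_{\varphi,f}.$$
So $[W_N]$ is bounded. Lemma 3(a) then bounds $[P^jW_N]$. ∎

## 4. A statement about measures on the Lie algebra

We use He's higher-rank version of Bourgain's projection theorem. Write $\mathcal N_\delta$ for covering numbers. For $k$-planes $J,J'\subset\mathbb R^{2k}$, let $\angle(J,J')$ be the absolute determinant formed from orthonormal bases of the two planes.

**Projection theorem** [He, Theorem 1]. *Given $0<\beta<2k$ and $c>0$, there is $\epsilon>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit ball and $J$ a random $k$-plane. Suppose that, for all $\rho\ge\delta$, all $z$ and all $J'$,*
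$$\mathcal N_\delta(A)\ge\delta^{-\beta+\epsilon},\quad \mathcal N_\delta(A\cap B(z,\rho))\le\delta^{-\epsilon}\rho^c\mathcal N_\delta(A),\quad \mathbb P(\angle(J,J')\le\rho)\le\delta^{-\epsilon}\rho^c.$$
*Then, with probability at least $1-\delta^\epsilon$, every $A'\subset A$ with $\mathcal N_\delta(A')\ge\delta^\epsilon\mathcal N_\delta(A)$ satisfies $\mathcal N_\delta(A'\bmod J)\ge\delta^{-\beta/2-\epsilon}$.*

**Proposition 5.** *Fix $0<\kappa<D/2$. For $L$ in an infinite set of positive integers, let $(\xi,\alpha,Z)$ be a random triple, with law depending on $L$, independent of $(g_i)$. Here $\xi$ is a probability measure on $\mathbf B$, $\alpha\in[\kappa,D-\kappa]$, and $Z$ has law $\xi$ given $(\xi,\alpha)$. Put $B_s=e^{-sL}\mathbf B$ and $\widehat B_s=\mathrm{Ad}(\gamma_L)^{-1}B_s$. Then it is impossible that, for all large $s$,*
$$\limsup_L\mathbb E\big[e^{\alpha s}\xi(Z+\tfrac1{2L}B_s)^{1/L}\big]\le1\le\liminf_L\mathbb E\big[e^{\alpha s}\xi(Z+3\widehat B_s)^{1/L}\big].\tag{6}$$

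*Proof.* Assume (6).

**Step 1: information.** For symmetric convex bodies $K,K'$ and $u\ge1$,
$$\int\frac{\xi(z+uK)}{\xi(z+K)}d\xi(z)\le(5u)^D,\qquad\int\frac{\xi(z+K)\,\xi(z+K')}{\xi(z+2(K\cap K'))\,\xi(z+2(K+K'))}d\xi(z)\le1.\tag{7}$$
Both follow from Fubini's theorem and the bound $\int_Y d\xi(z)/\xi(z+K)\le1$, valid whenever $Y-Y\subset K$. For the first, cover $uK$ by at most $(5u)^D$ translates of $K/2$. For the second, write the numerator as an integral over $(z_1,z_2)$. Then $z$ ranges over $Y=(z_1+K)\cap(z_2+K')$. This set is empty unless $z_2\in z_1+K+K'$, and for $z\in Y$ we have $z+2(K+K')\supset z_1+K+K'$.

Let $F_0$ be the flag in (F1), and let $F_1,F_2,\dots$ be further copies, independent of everything. A *word* is a subspace formed from the $U_j(F_l)$ by finitely many sums and intersections. It is an equivariant rational function of the flags, so by (F2) its dimension is almost surely constant. A word that is itself almost surely constant is $G$-invariant, hence equals $0$ or $\mathfrak g$.

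Let $\mathcal S\subset\mathbb R$ be a countable dense subgroup containing the $\lambda_j$. Scales $a<b$ and $s$ are positive elements of $\mathcal S$. For a word $U$, put
$$R_{a,b}(U)=B_b+(U\cap B_a).$$
We use only countably many bodies $K=K(L)$. By (7), the variables $-L^{-1}\log\xi(Z+K)$ are tight. Pass to a subsequence along which they converge jointly in law, together with $\alpha$. Call the limits $i(K)$ and $\alpha$, and put $i(s)=i(B_s)$. By (7), almost surely:

- if $K\subset e^{tL+o(L)}K'$ with $t\geq0$, then $i(K')\le i(K)+Dt$;
- $i(K)+i(K')\ge i(K\cap K')+i(K+K')$.

In particular, dilations by $e^{o(L)}$ do not affect $i$.

**Step 2: no loss of dimension.** Define
$$\Delta_{a,b}(U)=i(R_{a,b}(U))-\frac{\dim U}D\,i(a)-\Big(1-\frac{\dim U}D\Big)i(b).$$
This function of $U$ vanishes at $0$ and $\mathfrak g$, and is at least $-D(b-a)$. It is submodular, because $R_{a,b}$ respects sums and intersections up to dilations independent of $L$.

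We claim that $\Delta=\Delta_{a,b}$ is almost surely non-negative on words. Suppose instead that the infimum over words $U$ of $\operatorname{ess\,inf}\Delta(U)$ is $-M<0$. Let $e$ be the largest dimension in which this infimum is approached. Then $0<e<D$, and for some $\eta>0$ all words of larger dimension satisfy $\Delta\ge-M+2\eta$.

Choose $U$ of dimension $e$ with $\mathbb P(\Delta(U)<-M+\eta)>0$. Let $U'$ be the same word in fresh flags. For finite $L$, the variables $\Delta(U)$ and $\Delta(U')$ are independent and identically distributed given $(\xi,Z)$. By Cauchy–Schwarz, both are below $-M+\eta$ with positive probability, and this persists in the limit. On that event,
$$\Delta(U+U')\le\Delta(U)+\Delta(U')-\Delta(U\cap U')<-M+2\eta.$$
But $U$ is not constant, so $\dim(U+U')>e$. This contradiction proves the claim.

Put $s_j=s-\lambda_j$ and $H_j=B_{s_j}+\sum_{l<j}(U_l(F_0)\cap B_{s_l})$. Then $H_1=B_{s_1}$, and $i(H_r)=i(\widehat B_s)$ by (F1). Up to bounded dilation,
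$$H_{j+1}\cap B_{s_j}=R_{s_j,s_{j+1}}(U_j(F_0)),\qquad H_{j+1}+B_{s_j}=H_j.$$
Summing the corresponding submodular inequalities gives
$$i(\widehat B_s)\ge\sum_j\frac{d_j}D\,i(s_j)+\sum_{j<r}\Delta_{s_j,s_{j+1}}(U_j(F_0)).$$

**Step 3: equality.** Put $y(s)=\alpha s-i(s)$. Since $\sum d_j\lambda_j=0$, we get from (6) and convexity, for large $s$,
$$1\le\mathbb E\,e^{\alpha s-i(\widehat B_s)}\le\mathbb E\exp\Big(\sum_j\frac{d_j}Dy(s_j)\Big)\le\sum_j\frac{d_j}D\,\mathbb E\,e^{y(s_j)}\le1.$$
So the $y(s_j)$ are almost surely equal, and all the terms $\Delta$ above vanish.

Put $\ell=\lambda_1-\lambda_2=\lambda_{r-1}-\lambda_r$. Then $y$ is $\ell$-periodic, and hence bounded, on large scales. Call a word *critical* if $\Delta_{a,a+\ell}$ vanishes on it for all large $a$. All the $E(F_l)$ and $E(F_l)^\perp$ are critical. By submodularity and Step 2, sums and intersections of critical words are critical.

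**Step 4: a transverse critical word.** Write $E_i=E(F_i)$. Almost surely $E_1,E_2,E_3$ are in direct sum. By (F2), it suffices to check one configuration. Take $\mathfrak g_\theta$, $\mathfrak g_{-\theta}$ and $e^{\operatorname{ad}Y}\mathfrak g_\theta$ with $0\ne Y\in\mathfrak g_{-\theta}$. These are in direct sum because $\operatorname{ad}Y$ is injective on $\mathfrak g_\theta$.

Call an isomorphism $A:E_i\to E_j$, with $i\ne j$ in $\{1,2,3\}$, critical if its graph $\{v-Av\}$ is a critical word. For a fresh flag $F$, the space $E(F)^\perp\cap(E_i\oplus E_j)$ is such a graph. Inverses of critical maps are critical. So are compositions $E_i\to E_j\to E_l$ with distinct indices: add the two graphs and intersect with $E_i\oplus E_l$. Passing through $E_3$, we see that $AA'^{-1}A''$ is critical whenever $A,A',A'':E_1\to E_2$ are.

Let $A_1,\dots,A_{2k+1}:E_1\to E_2$ come from fresh flags. Let $J\subset V:=E_1\oplus E_2$ be the graph of $A_1A_2^{-1}A_3\cdots A_{2k+1}$. Both $J$ and $V$ are critical. We claim that, for all $k$-planes $J'\subset V$,
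$$\mathbb P\big(\angle(J,J')\le\rho\mid F_1,F_2\big)\le C(F_1,F_2)\,\rho^c.\tag{8}$$

After clearing denominators, a Plücker vector of $J$ is polynomial of bounded degree in the fresh flags. By (F2) and compactness of the Grassmannian, it suffices to find, for each $J'$, one choice of fresh flags with $J\cap J'=0$.

After conjugation, $E_1=\mathfrak g_\theta$ and $E_2=\mathfrak g_{-\theta}$. The choice $E(F)=e^{\operatorname{ad}Y}\mathfrak g_\theta$ gives $A=\frac12(\operatorname{ad}Y)^2$. As $2\theta$ is not a root, $\mathfrak g_{\pm\theta}$ generate a copy of $\mathfrak{so}(k+1,1)$. In its standard coordinates, $A$ is a fixed non-zero multiple of $|Y|^2$ times the reflection of $\mathbb R^k$ in $Y^\perp$. Our product therefore takes every value $uQ$, where $u\neq0$ has a fixed sign and $Q$ is orthogonal of determinant $-1$.

Write $J'=\{(M_1v,M_2v):v\in\mathbb R^k\}$. The map $M_1$ is injective on $\ker M_2$, so we can choose $Q$ with $QM_1(\ker M_2)=(\operatorname{im}M_2)^\perp$. Then $M_2+uQM_1$ is invertible for small $u\ne0$. This proves (8).

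**Step 5: contradiction.** Fix $\alpha_0$ in the support of the law of $\alpha$, and put $\beta=2k\alpha_0/D\in(0,2k)$. Let $\eta$ be small compared with the $\epsilon$ of the projection theorem. Since $\mathcal S$ is countable, there is a fixed large $a$ such that, with positive probability, $|\alpha-\alpha_0|<\eta$ and $y(s)\le y(a)+\eta$ for all $s\ge a$.

Put $b=a+\ell$, so that $y(b)=y(a)$. On this event, Step 2 and criticality give
$$i(b)-i(R_{s,b}(V))\le\beta(b-s)+O(\eta)\qquad(a\le s\le b),$$
$$i(b)-i(R_{a,b}(V))=\beta\ell+O(\eta),\qquad i(b)-i(R_{a,b}(J))=\beta\ell/2+O(\eta).$$

Return to finite $L$ and put $\delta=e^{-\ell L}$. Tile $\mathfrak g$ by products of a cube in $V$ and a cube in its Euclidean complement, whose diameters are the radii of $B_a$ and $B_b$ respectively. Let $M$ be the $\xi$-mass of the tile containing $Z$. As in (7), $\xi(Z+R_{a,b}(V))/M$ is at least $1$ and has bounded expectation.

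Use a finite $\eta$-dense set of scales $s$. With probability bounded below as $L\to\infty$, all of the following hold:

1. $\delta^{\beta+O(\eta)}M\le\xi(Z+B_b)\le\xi(Z+10B_b)\le\delta^{\beta-O(\eta)}M$;
2. $\xi(Z+10R_{s,b}(V))\le\delta^{-O(\eta)}e^{-\beta(s-a)L}M$ for all $s\in[a,b]$;
3. $\xi(Z+R_{a,b}(J))\ge\delta^{\beta/2+O(\eta)}M$.

Fix $\xi,F_1,F_2$ and a tile for which the conditional probability is still bounded below and the constant in (8) is bounded. Now $Z$ and $J$ are independent. Take the points of the tile that satisfy 1 and 2, project them to $V$, and rescale to the unit ball. Call the resulting set $A$. Let $A_J\subset A$ come from the points that also satisfy 3.

For a set of $J$ of probability bounded below, the latter points have mass at least $cM$. Counting with 1, 2 and 3 gives, for these $J$ and $\rho\ge\delta$,
$$\mathcal N_\delta(A_J)\ge\delta^{-\beta+O(\eta)},\quad\mathcal N_\delta(A\cap B(z,\rho))\le\delta^{-O(\eta)}(\rho/\delta)^\beta,\quad\mathcal N_\delta(A_J\bmod J)\le\delta^{-\beta/2-O(\eta)}.$$
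Together with (8), this contradicts the projection theorem. ∎

## 5. From positive dimension to almost full dimension

For a finite measure $\nu$ on $X$ and $z\in X$, define a measure on $G$ by
$$\nu_z(A)=\int\#\{h\in A:hz=x\}\,d\nu(x).$$
Then $\nu_{hz}(A)=\nu_z(Ah)$ and $(g\nu)_{gz}(A)=\nu_z(g^{-1}Ag)$. Unimodularity gives
$$\iint\Phi(hz,h)\,d\nu_z(h)\,dm(z)=\iint\Phi(x,h)\,dh\,d\nu(x).\tag{9}$$
Put $\rho_t\nu(z)=\nu_z(O_t)/\operatorname{vol}O_t$, so that $\nu(S_tw)=\int w\,\rho_t\nu\,dm$. For $p=1/L$, define
$$a_\nu(t)=\int(\rho_t\nu)^{1+p}\,dm.$$
By (9), with $A=g^{-1}O_tg$,
$$a_{g\nu}(t)=\int_X\frac1{\operatorname{vol}A}\int_A\Big(\frac{\nu_x(Au)}{\operatorname{vol}A}\Big)^pdu\,d\nu(x).\tag{10}$$
For $v\ge\log|g|$, and with $C$ independent of $p$,
$$a_{g\nu}(t)\le Ca_\nu(t+v)\le C^2e^{pDv}a_\nu(t).\tag{11}$$
For the first inequality, $O_{t+v}\subset A$ gives $\nu_z(A)\le\int_{A^2}\rho_{t+v}\nu(hz)\,dh$; apply Minkowski's inequality. The second is clear for $v\le3$. For $v\ge3$ it follows from (10), since $O_{t+v}^2\subset O_tu$ for all $u\in O_{t+1}$.

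**Proposition 6.** *Fix $0<\kappa<D/2$. The following holds for all large $L$. Let $\psi$ satisfy $\psi(0)=0$ and $\kappa\le\psi'\le D-\kappa$, with $\psi'$ Lipschitz of constant $L^{-2}$. For $T>0$, put*
$$\mathcal E(\nu)=\int_0^Te^{-p\psi(t)}a_\nu(t)\,dt,\qquad\partial(\nu)=a_\nu(0)+e^{-p\psi(T)}a_\nu(T).$$
*Then every finite measure $\nu$ satisfies*
$$\mathcal E(\mu^L*\nu)\le\mathbb E\,\mathcal E(\gamma_L\nu)\le(1-1/L)\,\mathcal E(\nu)+L^2\partial(\nu).$$

*Proof.* The first inequality is Jensen's. Suppose that the second fails for infinitely many $L$, with $\psi,T,\nu$ depending on $L$. We derive (6).

By (11), $\mathcal E(g\nu)\le C|g|^{D/L}\mathcal E(\nu)$, and $|\gamma_L|^{D/L}$ has bounded second moment. Hence $0<\mathcal E(\nu)<\infty$ and $\partial(\nu)\le CL^{-2}\mathcal E(\nu)$. By (11), the values of $t$ within $O(L)$ of $0$ or $T$ contribute $o(\mathcal E(\nu))$ to both $\mathcal E(\nu)$ and $\mathbb E\,\mathcal E(\gamma_L\nu)$. For large fixed $s$, the event $|\gamma_L|>e^{(s-1)L}$ is also negligible.

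Choose $(t,z)\in[0,T]\times X$ with probability density $e^{-p\psi(t)}\rho_t\nu(z)^{1+p}/\mathcal E(\nu)$. Put $\alpha=D-\psi'(t)$. Let $\xi$ be the image of the normalized restriction $\nu_z|_{O_t}$ under $h\mapsto Z=e^t\log h$.

Let $|g|\le e^{(s-1)L}$, $t\ge3sL$ and $A=g^{-1}O_{t+sL}g$. For any $O'\subset O_t$ of positive volume, (9) and (10) give
$$a_{g\nu}(t+sL)=\frac1{\operatorname{vol}O'}\int_X\int_{O'}\frac1{\operatorname{vol}A}\int_A\Big(\frac{\nu_z(Auh)}{\operatorname{vol}A}\Big)^pdu\,d\nu_z(h)\,dm(z).\tag{12}$$
For $h\in O_t$ and $\|Y\|=O(e^{-t})$, we have $\log(e^Yh)=\log h+Y+O(e^{-t}\|Y\|)$. Moreover,
$$(\operatorname{vol}O_t/\operatorname{vol}A)^p\,e^{-p\psi(t+sL)}=e^{\alpha s+o(1)}e^{-p\psi(t)}.$$

First take $g=\gamma_L$ and $O'=\exp((1-1/L)e^{-t}\mathbf B)$. Then $Auh\subset O_t$ and $e^t\log(Auh)\subset Z+3\widehat B_s$. Integrating (12) gives
$$\mathbb E\,\mathcal E(\gamma_L\nu)/\mathcal E(\nu)\le\mathbb E\big[e^{\alpha s}\xi(Z+3\widehat B_s)^p\big]+o(1).$$
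This is the second inequality in (6).

Next take $g=e$ and $O'=O_t$. Restrict $u$ to $\exp((1-1/L)e^{-t-sL}\mathbf B)$, which is a proportion $1-o(1)$ of $A$. Then $e^t\log(Auh)\supset Z+B_s/(2L)$. Integrating (12) over $3sL\le t\le T-sL$ gives the first inequality in (6). This contradicts Proposition 5. ∎

Call $\nu$ *$T$-regular*, with parameters $(p,C_0)$, if
$$a_\nu(t)\le C_0e^{p\tau t/2}\qquad(0\le t\le T).$$
This property passes to smaller measures.

**Proposition 7.** *For each $\kappa_0>0$ there are $p,c_1,C_1>0$ with the following property. Let $\nu$ have mass at most $1$, let $R\ge T\ge1$, and suppose that*
$$\nu(\operatorname{sys}^{-\sigma})\le H,\qquad\nu\otimes\nu\{d\le e^{-R}\}\le e^{-\kappa_0T}.$$
*Then $\mu^n*\nu$ is $c_1T$-regular for all $n\ge C_1R$, with $C_0$ depending only on $H$ and $\kappa_0$.*

*Proof.* Put $\kappa_1=\min(\kappa_0,\sigma)$ and $\kappa=\min(\tau/2,\kappa_1/4)$. Fix $L$ as in Proposition 6, with $2Dp\le\sigma$. Write $\nu_n=\mu^n*\nu$. By (1), (10) and Lemma 1, $a_{\nu_n}(0)\le C_H$ for all $n$.

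For $n\ge CR$, Lemma 1 and Markov's inequality give
$$\mathbb E\,(\gamma_n\nu\otimes\gamma_n\nu)\{d\le e^{-T}\}\le C_He^{-\kappa_1T}.$$
By (1), any measure $\nu'$ satisfies $\nu'_x(O_T^2)\le C\operatorname{sys}(x)^{-D}\nu'(B(x,e^{-T}))$. So (10), Cauchy–Schwarz and Jensen's inequality give
$$a_{\nu_n}(T)\le C_He^{p(D-\kappa_1)T}\qquad(n\ge CR).$$

Put $T_0=\kappa_1T/(2D)$. Let $\psi'=\kappa$ on $[0,T_0]$, and let $\psi'$ then increase at rate $L^{-2}$ until it reaches $D-\kappa$. Then $\psi(T)\ge(D-\kappa_1)T-C$. Hence $\partial(\nu_n)\le C_H$ for $n\ge CR$.

By (11), $\mathcal E(\nu_n)\le C_HTe^{pDT}$ for all $n$. Iterating Proposition 6 therefore gives $\mathcal E(\nu_n)\le C_H$ for $n\ge C_1R$. By (11) again, $a_{\nu_n}(t)\le C_He^{p\kappa t}$ for $t\le T_0$. ∎

## 6. Comparison with smoothed measures

**Lemma 8.** *Let $w=P^jW_N$ and let $\nu$ have mass at most $1$. Suppose that $\mu^n*\nu$ is $T_n$-regular for every $n\ge0$, with fixed parameters $(p,C_0)$ and $T_n\le T_{n+1}\le T_n+1$. Then*
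$$|\nu(w)-\nu(S_{T_0}w)|\le C\sum_{n\le j+N}e^{-c_pT_n},\qquad c_p=\frac{\tau p}{2(1+p)},$$
*where $C$ depends only on $p,C_0,\varphi,f$.*

*Proof.* Write $w_0=w$, $w_{j+N}=0$ and $w_n=\varphi_n+(1-f_n)Pw_{n+1}$. Here $(\varphi_n,f_n)$ equals $(0,0)$ for $n<j$ and $(\varepsilon\varphi,\varepsilon f)$ afterwards. Put
$$\zeta_0=\nu,\qquad\zeta_n'=(1-f_n)\zeta_n,\qquad\zeta_{n+1}=\mu*\zeta_n'.$$
Then $\zeta_n\le\mu^n*\nu$ and $\nu(w)=\sum_n\zeta_n(\varphi_n)$. The functions $\varphi_n,f_n$ are uniformly Lipschitz. By telescoping, it therefore suffices to prove
$$|\zeta_n'(S_{T_n}Pu)-\zeta_n'(PS_{T_{n+1}}u)|\le Ce^{-c_pT_n}\qquad\text{for }u=w_{n+1}.$$

Split $u=u'+u''$ with $u'=S_{T_n/2}u$. The function $u'$ is bounded by $1$ and is $Ce^{T_n/2}$-Lipschitz. Its contribution is at most $C\,\mathbb E\min(1,|g_1|e^{-T_n/2})\le Ce^{-\tau T_n/2}$.

By Lemma 4, $\|u''\|_2\le Ce^{-\tau T_n/2}$, and $|u''|\le1$. So $u''$ has norm at most $Ce^{-2c_pT_n}$ in $L^{(1+p)/p}$. By regularity, $\rho_{T_n}\zeta_n'$ and $\rho_{T_{n+1}}\zeta_{n+1}$ have norm at most $Ce^{c_pT_n}$ in $L^{1+p}$. Hölder's inequality bounds the contribution of $u''$. ∎

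The next lemma gives all our statements on stationary measures.

**Lemma 9.** *Let $\mathcal I$ be a family of $m$-null Borel sets. Assume:*

- *outside a set in $\mathcal I$, the walk is almost surely dense;*
- *for each $f$ there is $c_f>0$ such that, for each $\varphi$, $\limsup_{\varepsilon\to0}W^\varepsilon\ge c_f\,m(\varphi)$ outside a set in $\mathcal I$.*

*Then every stationary Radon measure $\nu$ vanishing on $\mathcal I$ is a multiple of $m$.*

*Proof.* The shift on paths preserves $\mathbb P_\nu=\int\mathbb P_x\,d\nu(x)$, and $\sum f(x_n)=\infty$ almost everywhere. By Hopf's ratio ergodic theorem, $\sum_{n<N}\varphi(x_n)/\sum_{n<N}f(x_n)$ converges almost everywhere to a limit $\Phi$ with $\int f(x_0)\Phi\,d\mathbb P_\nu=\nu(\varphi)$.

By Abel summation, the series defining $W^\varepsilon$ is a weighted average of these ratios. The weight of each fixed $N$ tends to $0$ with $\varepsilon$. So $W^\varepsilon(x)\to\mathbb E_x\Phi$ for $\nu$-almost every $x$. It follows that $\nu(\varphi)\ge c_f\nu(f)m(\varphi)$. Hence, if $\nu(f)>0$, then $\nu$ dominates a positive multiple of $m$ on $\{f>0\}$.

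For $\lambda>0$, the measure $\nu'=\min(\nu,\lambda m)$ satisfies $\mu*\nu'\le\nu'$. Therefore $\nu'\ge\sum_n\mu^n*(\nu'-\mu*\nu')$, and recurrence forces $\mu*\nu'=\nu'$. So the positive and negative parts of $\nu-\lambda m$ are stationary and vanish on $\mathcal I$. They are mutually singular, so by the previous paragraph one of them is zero. As this holds for every $\lambda$, $\nu$ is a multiple of $m$. ∎

## 7. Proof of Theorem A

Call a probability measure $\nu$ *admissible* if, for fixed parameters $(p,C_0)$ and all large $n$, the measure $\nu_n=\mu^n*\nu$ is $T_n$-regular, where $T_n\le T_{n+1}\le T_n+1$ and $\sum e^{-c_pT_n}<\infty$.

**Proposition 10.** *If $\nu$ is admissible, then $\nu(\Omega)=0$. If moreover $X$ is recurrent, then $\nu(W^\varepsilon)\to m(\varphi)/m(f)$ as $\varepsilon\to0$.*

*Proof.* Lemma 8, with $N\to\infty$, gives
$$\sup_{j,\varepsilon}\big|\nu_n(P^jW^\varepsilon)-\nu_n(S_{T_n}P^jW^\varepsilon)\big|\longrightarrow0\quad\text{as }n\to\infty.\tag{13}$$
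We use the standard capacity criteria for Brownian motion [Gr].

*Suppose $X$ is transient.* Then $|\langle f,w\rangle|\le C_f\|\nabla w\|_2$ for $w\in H^1(X)$. By (2) and Lemma 3(b), it follows that $|\langle f,w\rangle|\le C_f\mathcal D(w)^{1/2}$ for all $w\in L^2$. For $w=\sum_{n<N}P^nf$ we have $\mathcal D(w)\le\langle f,w\rangle$, so $\langle f,w\rangle\le C_f^2$. Since $f$ is arbitrary, $\sum_nP^nf<\infty$ $m$-almost everywhere.

Take $\varphi=f$. Then $P^jW^\varepsilon\le\sum_{n\ge j}P^nf\to0$ $m$-almost everywhere. By (13), $\nu(P^jW^\varepsilon)\to0$ as $j\to\infty$. But $P^jW^\varepsilon(x)\ge\mathbb P_x(\sum f(x_n)=\infty)$ by (3). Using countably many $f$, we get $\nu(\Omega)=0$.

*Suppose $X$ is recurrent.* Then we can choose $\chi$ in (5) with $\omega(\chi)\le C\|\nabla\chi\|_2$ arbitrarily small. Letting $N\to\infty$ first gives $m(fPW^\varepsilon)=m(\varphi)$. By (4), $\omega(W_N)\le C_\varphi\sqrt\varepsilon$. So every weak-$*$ limit of $W^\varepsilon$ in $L^\infty$ is $G$-invariant, and must be the constant $m(\varphi)/m(f)$.

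Also $|\nu(W^\varepsilon)-\nu_n(W^\varepsilon)|\le n\varepsilon\|f\|_\infty$. Let $\varepsilon\to0$ and then $n\to\infty$ in (13). This gives the asserted limit. For $\varphi=f$, (3) shows that $\sum f(x_n)=\infty$ almost surely. Using countably many $f$, we get $\nu(\Omega)=0$. ∎

**Proof of Theorem A(2).** A Borel set of positive Hausdorff dimension carries a compactly supported probability measure with $\nu(B(x,\rho))\le C\rho^c$. Apply Proposition 7 with $R=T=n/C_1$. It shows that $\nu$ is admissible, with $T_n$ proportional to $n$.

By Proposition 10, $\Omega$ has dimension zero. If $X$ is recurrent, the reverse Fatou lemma shows in the same way that $\{\limsup W^\varepsilon<m(\varphi)/m(f)\}$ has dimension zero. Lemma 9 applies. ∎

For part (1) we show that Dirac masses are admissible. The errors in Lemma 8 need only be summable, so the following weak separation suffices.

**Lemma 11.** *Suppose $\Gamma_\mu$ is dense. Let $x\in X$, $A>0$ and $\nu_n=\mu^n*\delta_x$. Then $\nu_n\otimes\nu_n\{d\le e^{-n}\}\le n^{-A}$ for all large $n$.*

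*Proof.* Put $\zeta=n^{-1/2}$ and $k_t(y,z)=\int(\rho_t\delta_y\cdot\rho_t\delta_z)^{1/2}dm$. This kernel is positive definite and lies between $1-Ce^td(y,z)$ and $1$. It vanishes when $d(y,z)\ge Ce^{-t}$. Consequently the positive definite kernel
$$K=e^{-\zeta n}+\int_0^n\zeta e^{-\zeta(n-t)}k_t\,dt$$
satisfies $K\le1$ and
$$K(y,z)=(1+O(\zeta))\min\big(1,\ e^{-n}/\bar d(y,z)\big)^\zeta.$$
Write $\|\nu\|^2=\iint K\,d\nu\,d\nu$. Each $g$ changes inner products of positive measures by a factor at most $(1+O(\zeta))|g|^\zeta$, in either direction.

Let $\nu=\nu_j$, and suppose that $\|\mu*\nu\|^2>(1-n^{-1/3})\|\nu\|^2$. We claim that $\|\nu\|^2\le n^{-A-1}$, for large $n$ and uniformly in $j$.

Put $l(g)=\|g\nu-\nu\|/\|\nu\|$. The variance identity and $\mu\{e\}\ge1/2$ give $\int l^2d\mu\le Cn^{-1/3}$. On any fixed compact set, $l$ is symmetric and subadditive up to $O(\sqrt\zeta)$. Since $\Gamma_\mu$ is dense, every fixed non-empty open set therefore contains an element with $l=O(n^{-1/6})$.

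Fix a small $\eta$ and an orthonormal basis $(Y_i)$ of $\mathfrak g$. Choose such elements $a_i$ within $\eta^2$ of $\exp(\eta Y_i)$. Put $h_1=a_1$. As $\mathfrak g$ has trivial centre, we can successively choose commutators $h_{q+1}=[a_{i(q)},h_q]$ with
$$c\eta\,d(h_q,e)\le d(h_{q+1},e)\le C\eta\,d(h_q,e).$$
Put $M=\lfloor\eta^{-1/2}\rfloor$ and $J=\lfloor(\log n)/10\rfloor$. Consider the $M^J$ elements $h=h_1^{e_1}\cdots h_J^{e_J}$ with $0\le e_q<M$. They lie in $O_0$. Looking at the first differing exponent shows that they are $n^{-C_\eta}$-separated. They also satisfy $l(h)\le C_\eta2^Jn^{-1/6}\le1/2$.

So the average $\bar\nu$ of the measures $h\nu$ has $\|\bar\nu\|\ge\|\nu\|/2$. By (1), at most $C\operatorname{sys}(y)^{-D}$ of the elements $h$ send $y$ into a given ball of radius $e^{-n/2}$. Using Lemma 1,
$$\|\bar\nu\|^2\le Ce^{-\sqrt n/2}+\int\min\big(1,CM^{-J}\operatorname{sys}^{-D}\big)d\nu\le Ce^{-\sqrt n/2}+C_xM^{-J\sigma/D}.$$
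For $\eta$ small in terms of $A$, this proves the claim.

We always have $\|\nu_{j+1}\|^2\le2\|\nu_j\|^2$. By the claim and induction on $j$, $\|\nu_n\|^2\le\max(e^{-n^{2/3}},2n^{-A-1})$. Finally, $K\ge1/2$ on $\{d\le e^{-n}\}$. ∎

**Proof of Theorem A(1).** Apply Proposition 7 to $\nu_n=\mu^n*\delta_x$, with $\kappa_0=1$, $R=n$ and $T=A\log n$. It shows that $\nu_j$ is $(\frac12c_1A\log j)$-regular for large $j$. The constants $p$ and $c_1$ do not depend on $A$. Taking $A$ large shows that $\delta_x$ is admissible for every $x$. Apply Proposition 10, and then Lemma 9 with $\mathcal I=\{\emptyset\}$. ∎

## 8. Proof of Theorem B

Assume the hypotheses of Theorem B. In particular, $\operatorname{sys}$ is bounded below. The first step shows that, of two nearby points, at least one quickly generates positive dimension.

**Lemma 12.** *There are $c_0,\kappa_0>0$ such that the following holds for large $T$. Let $e^{-T-1}<d(x,y)\le e^{-T}$ and $n=\lfloor c_0T\rfloor$. For some $z\in\{x,y\}$, the measure $\mu^n*\delta_z$ dominates a measure $\nu'$ of mass at least $1/3$ with*
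$$\nu'\otimes\nu'\{d\le e^{-2T}\}\le e^{-\kappa_0T}.$$

*Proof.* Write $y=\exp(Y)x$ with $\|Y\|\asymp e^{-T}$. Choose $c_0$ so that $|\gamma_n|\le e^{T/4}$ with probability $1-o(1)$. Let $F$ be as in (F1). Let $E'=E(F')$, where $F'$ is an independent $\mu$-stationary flag. Then $\mathrm{Ad}(\gamma_n)E'$ has the same law as $E'$.

Almost surely $\mathfrak g=E'\oplus E(F)^\perp$. By (F2), the angle between $Y$ and $E(F)^\perp$ is bounded below in probability, uniformly in $Y$. Decompose $Y$ along this direct sum and apply (F1). With probability $1-o(1)$, the direction of $\mathrm{Ad}(\gamma_n)Y$ is within $e^{-n(\lambda_1-\lambda_2)/2}$ of $\mathrm{Ad}(\gamma_n)E'$.

Call a point *heavy* for $z$ if its closed $e^{-2T}$-ball has $\mu^n*\delta_z$-mass greater than $e^{-\kappa_0T}$. The heavy points are covered by at most $e^{\kappa_0T}$ balls of radius $3e^{-2T}$. If the lemma fails, then with probability at least $1/3$, $\gamma_nx$ is heavy for $x$ and $\gamma_ny$ is heavy for $y$.

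When $|\gamma_n|\le e^{T/4}$, the two balls containing these points determine $\mathrm{Ad}(\gamma_n)Y$ up to $O(e^{-2T})$. They therefore determine its direction up to $O(e^{-3T/4})$. So, with probability at least $1/4$, the space $\mathrm{Ad}(\gamma_n)E'$ passes within $e^{-cT}$ of one of at most $e^{2\kappa_0T}$ fixed directions.

No line lies in every $E(F')$. By (F2) and compactness, each fixed direction has probability at most $Ce^{-c'T}$, with $c'$ independent of $\kappa_0$. This is a contradiction if $2\kappa_0<c'$. ∎

**Proposition 13.** *For each $f$ there is $c_f>0$ such that, for each $\varphi$ and all large integers $T$, the following holds. If $x,y\in B(o,T)$ and $e^{-T-1}<d(x,y)\le e^{-T}$, then*
$$\max\big(W^{1/T}(x),W^{1/T}(y)\big)\ge c_f\,m(\varphi).$$

*Proof.* Put $\varepsilon=1/T$ and assume $\varphi\ne0$. Combine Lemma 12, Proposition 7 and the law of large numbers for $\sum\log|g_i|$. We get $z\in\{x,y\}$, a time $n_1\le CT$, and a measure $\nu\le\mu^{n_1}*\delta_z$ such that:

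- $\nu$ has mass at least $1/4$ and is carried by $B(o,C_2T)$;
- $\mu^n*\nu$ is $c_1T$-regular for every $n\ge0$, with parameters independent of $T$.

For every $N$,
$$W^\varepsilon(z)\ge(1-\varepsilon\|f\|_\infty)^{n_1}\nu(W_N)\ge c_f\,\nu(W_N).$$
So it suffices to bound $\nu(W_N)$ from below for one $N$.

*Choice of $N$.* Put $c_2=c_pc_1/4$. Let $\chi$ equal $1$ on $B(o,2C_2T)$, vanish outside $B(o,e^{c_2T})$, and be affine in $\log d(o,\cdot)$ in between. Quadratic growth gives
$$\omega(\chi)^2\le C/T,\qquad m(\chi)\le Ce^{2c_2T}.$$
By pigeonholing, some $N\le e^{3c_2T}$ satisfies $m((W_{N+1}-W_N)\chi)\le Ce^{-c_2T}$. Write $W=W_N$. For fixed $t$, Lemma 8 with $T_n=\min(t+n,c_1T)$ gives
$$\nu(W)\ge\nu(S_tW)-C_{\varphi,f}\,e^{-c_pt}-o(1).\tag{14}$$

*Lower bound near $o$.* By (4), $\omega(W)\to0$. So on each fixed compact set, $W$ and $PW$ are within $o(1)$ in $L^2$ of a constant $\bar w=\bar w(T)$. By (5),
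$$m(\varphi)\le m(f)\bar w+C\sqrt{m(\varphi)\bar w}+o(1).$$
Hence $\bar w\ge2\lambda_*$ for large $T$, where $\lambda_*=c_f'\,m(\varphi)$.

*Propagation.* Fix $\lambda\in(0,1]$ and put $v=(\lambda\chi-W)_+$. Since $P$ preserves positivity,
$$\mathcal D(v)\le\langle(1-P)(\lambda\chi-W),v\rangle.$$
On $\{v>0\}$ we have $PW\le2W_{N+1}\le2\lambda+2(W_{N+1}-W_N)$. So (4) and Lemma 3(c) give
$$\mathcal D(v)\le C\lambda\,\omega(\chi)\omega(v)+2\varepsilon\lambda^2m(f)+Ce^{-c_2T}.$$
By Lemma 3(b), $\omega(v)^2\le C_f\lambda^2/T$ for large $T$.

For $u,u'\in X$, bounded geometry gives
$$\int_{O_0}|v(hu)-S_0v(u)|^2dh\le C\omega(v)^2,\qquad|S_0v(u)-S_0v(u')|^2\le C(1+d(u,u'))\,\omega(v)^2.\tag{15}$$
Indeed, when $d(u,u')\le1$, both left sides are at most $C\int_{B(u,C)}\int_{K}|v(hu'')-v(u'')|^2dh\,dm(u'')$, for a fixed compact $K\subset G$. For general $u,u'$, sum along a minimizing geodesic and use Cauchy–Schwarz.

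Let $b_\lambda(u)$ be the proportion of $h\in O_0$ with $W(hu)<\lambda$. Let $u,u'\in B(o,C_2T)$, and suppose $b_\lambda(u)\le1/2$. By (15), $S_0v(u)\le C_f\lambda/\sqrt T$. If $d(u,u')\le c_3T$, with $c_3$ small in terms of $f$, then $S_0v(u')\le\lambda/4$. Chebyshev's inequality now gives $b_{\lambda/2}(u')\le C_f/T$.

Start from $b_{\lambda_*}(o)\le1/2$ and repeat this $J=\lceil C_2/c_3\rceil$ times. We obtain $b_{2^{-J}\lambda_*}\le C_f/T$ throughout $B(o,C_2T)$. So for each fixed $t$, we have $S_tW\ge2^{-J}\lambda_*-o(1)$ on this ball.

In (14), choose $t$ large in terms of $\varphi$ and $f$, and then take $T$ large. This gives $\nu(W)\ge2^{-J}\lambda_*/8$, where $J$ depends only on $f$. ∎

**Proof of Theorem B.** Fix $\varphi,f$ and a large integer $j$. Consider the points $x\in B(o,j)$ with $W^\varepsilon(x)<c_fm(\varphi)$ for all $\varepsilon\le1/j$. By Proposition 13 they are uniformly separated, hence finite in number. Therefore
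$$\limsup_{\varepsilon\to0}W^\varepsilon\ge c_f\,m(\varphi)\quad\text{outside a countable set}.\tag{16}$$

(1) Put $h(x)=\mathbb P_x(\sum f(x_n)=\infty)$. By (3) and (16), $h$ is bounded below by a positive constant outside a countable set $\Sigma$.

Only countably many starting points can reach $\Sigma$ with positive probability. Indeed, $\{g:gx\in\Sigma\}$ is countable, so such an $x$ must lie in $g^{-1}\Sigma$ for an atom $g$ of some $\mu^n$. From any other point, $h(x_n)$ stays bounded below. By Lévy's zero–one law, $h(x_n)$ converges to the indicator of $\{\sum f(x_n)=\infty\}$. Hence $h(x)=1$. Using countably many $f$ proves (1).

(2) Apply Lemma 9, with $\mathcal I$ the family of countable sets.

(3) Choose $\mu$ supported on a finite subset of $\Gamma\cup\{e\}$ that generates a Zariski-dense semigroup. Take $\varphi=f$ supported outside $Y$. Then $W^\varepsilon$ vanishes on $Y$ for all $\varepsilon$. By Proposition 13, $Y$ has no accumulation point. ∎

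## References

[Be1] T. Bénard, *Some asymptotic properties of random walks on homogeneous spaces*, arXiv:2104.13181.

[Be2] T. Bénard, *Drift of random walks on abelian covers of finite volume homogeneous spaces*, arXiv:2010.12830.

[Be3] T. Bénard, *Radon stationary measures for a random walk on $\mathbb T^d\times\mathbb R$*, arXiv:2006.05742.

[BH] T. Bénard, W. He, *Effective equidistribution of random walks on simple homogeneous spaces*, arXiv:2511.13512.

[BQ1] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).

[BQ2] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[BFLM] J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, *Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus*, J. Amer. Math. Soc. 24 (2011).

[Br1] C. Bruère, *Un critère de récurrence pour certains espaces homogènes*, arXiv:1607.05698.

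[Br2] C. Bruère, *Un contre-exemple à la dichotomie récurrence/transience sur les espaces homogènes*, arXiv:1607.05694.

[CG] J.-P. Conze, Y. Guivarc'h, *Ergodicity of group actions and spectral gap, applications to random walks and Markov shifts*, Discrete Contin. Dyn. Syst. 33 (2013).

[DD] J. DeWitt, D. Dolgopyat, *Conservative coexpanding on average diffeomorphisms*, preprint, 2025.

[EL] A. Eskin, E. Lindenstrauss, *Random walks on locally homogeneous spaces*, preprint.

[EM] A. Eskin, G. Margulis, *Recurrence properties of random walks on finite volume homogeneous manifolds*, in Random Walks and Geometry, de Gruyter, 2004.

[GLM] T. Gelander, A. Levit, G. Margulis, *Effective discreteness radius of stabilizers for stationary actions*, Michigan Math. J. 72 (2022).

[Gr] A. Grigor'yan, *Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds*, Bull. Amer. Math. Soc. 36 (1999).

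[He] W. He, *Orthogonal projections of discretized sets*, J. Fractal Geom. 7 (2020), 271–317.

[HR] H. Hennion, B. Roynette, *Un théorème de dichotomie pour une marche aléatoire sur un espace homogène*, Astérisque 74 (1980).

[Ka] V. Kaimanovich, *Lyapunov exponents, symmetric spaces, and a multiplicative ergodic theorem for semisimple Lie groups*, J. Soviet Math. 47 (1989).

[Pr] R. Prohaska, *Spread out random walks on homogeneous spaces*, arXiv:1910.00467.

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.
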